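\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{key}{Key Lemma}
\newtheorem*{main}{Main Lemma}
\newtheorem*{hol}{Holonomy Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\renewcommand{\S}{\mathcal{S}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Diff}{\operatorname{Diff}}

\title{The strong rigidity property for holomorphic\\ foliations by curves in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

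\begin{document}
\maketitle

\begin{abstract}
We prove that a holomorphic foliation by curves with ample canonical bundle on a projective manifold is determined, together with the manifold, by its transverse structure. More precisely, a transversely holomorphic conjugacy between two such foliations can be deformed along the leaves to a unique isomorphism. The conjugacy need not be close to the identity and no invariant subvariety is required. The singularities are arbitrary as long as they have codimension at least three; on surfaces we ask them to be hyperbolic. The proof rests on a nonlinear version of the Kodaira vanishing theorem.

It follows that topological equivalence implies projective equivalence for almost every foliation of degree $d\geq n$ on $\P^n$ tangent to a flag, and on a nonempty open set of foliations of each degree $d\geq2$ on $\P^n$, $n\geq3$. We also show that in dimension at least four a polynomial vector field with finitely many singular points at infinity is determined by its transverse structure near infinity, with no genericity assumption.
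\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a projective manifold of dimension $n\geq2$. A \emph{foliation by curves} $\F$ on $X$ is a line bundle $T_\F$ with a morphism $\iota\colon T_\F\to TX$ whose zero set $\Sigma$ has codimension at least two. The leaves fill the regular set $X^*=X\setminus\Sigma$. The dual $K_\F$ of $T_\F$ is the \emph{canonical bundle} of $\F$. For a second foliation $\F'$ we write $X'$, $\Sigma'$, $X'^*$. A singular point is \emph{hyperbolic} if the eigenvalues of a local generator are nonzero and have pairwise non--real ratios.

\begin{remark}
A foliation of degree $d$ on $\P^n$ has $K_\F=\mathcal O(d-1)$, which is ample exactly when $d\geq2$. A generic polynomial vector field of degree $d$ on $\C^n$ induces such a foliation, and the hyperplane at infinity is then invariant.
\end{remark}

A \emph{conjugacy} from $\F$ to $\F'$ is a homeomorphism $H\colon X\to X'$ that maps $\Sigma$ onto $\Sigma'$ and leaves onto leaves. We use the same word for the restrictions of two foliations to open sets. If there is a conjugacy preserving the orientation of the leaves, the foliations are \emph{topologically equivalent}.

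\begin{definition}
A continuous map from a complex manifold to $X'^*$ is \emph{transversely holomorphic} if its composition with every local submersion defining $\F'$ is holomorphic. A conjugacy is transversely holomorphic if its restriction to the regular set is. Two maps to $X'$ are \emph{leafwise homotopic} if they are joined by a homotopy during which every point stays in one leaf of $\F'$ or at one singular point.
\end{definition}

\subsection{Rigidity of foliations by curves}

The guiding principle of the subject is that topological equivalence of generic polynomial foliations should imply their affine equivalence. Ilyashenko and Moldavskis \cite{IM11} state it in all dimensions. Its literal form is the following property (see \cite[Section 28]{IY08} for the various notions of rigidity).

\begin{definition}
A foliation $\F$ on $\P^n$ is \emph{ideally rigid} if every foliation by curves on $\P^n$ topologically equivalent to $\F$ is the image of $\F$ under a projective transformation.
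\end{definition}

A proof of rigidity has two halves. The first is dynamical: if the holonomy is rich enough, conjugacies are transversely holomorphic. In the plane this goes back to Ilyashenko, Shcherbakov and Nakai \cite{Ily78,Shc84,Nak94}; for higher dimensions see \cite{GM88,LR03}. The second half has to recover the foliation from its transverse structure. This has been done for deformations and for conjugacies close to the identity \cite{Ily78,GM88,GM89,LNSS98,LR03}.

Much less is known far from the identity. For a generic foliation of $\P^2$ with an invariant line, Ilyashenko \cite{Ily11} showed that the topological class contains at most countably many affine classes. In degree two the number is at most $240$ by \cite{IM11}. Ram\'irez \cite{Ram14} reduced it to one by proving, through a computation of jets of order six, that the holonomy group at infinity determines the foliation. These arguments depend on the plane and on the invariant line. We know of no result of this kind for nonlinear foliations in dimension three or more.

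The first half can fail on open sets. The Jouanolou foliation of $\P^2$ is structurally stable, by Alvarez and Deroin \cite{AD25} in degree two and by Gehlawat \cite{Geh26} in every degree. We shall see that the second half holds in great generality.

\subsection{Statement of the theorems}

Our main result is an analogue for foliations of the strong rigidity theorems of Mostow and Siu.

\begin{theorem}\label{thm:main}
Let $\F$ and $\F'$ be foliations by curves with ample canonical bundles on projective manifolds $X$ and $X'$ of dimension $n\geq2$. Suppose that $\Sigma$ has codimension at least three, or that $n=2$ and the singular points of $\F$ are hyperbolic. Then every transversely holomorphic conjugacy from $\F$ to $\F'$ is leafwise homotopic on $X^*$ to a unique isomorphism $\Phi\colon X\to X'$, and $\Phi$ maps $\F$ to $\F'$.
\end{theorem}

For $n\geq3$ this covers all foliations of degree at least two on $\P^n$ with isolated singularities, however degenerate. On projective space a small part of the conjugacy is already enough.

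\begin{theorem}\label{thm:plane}
Let $\F,\F'$ be foliations of degree at least two on $\P^n$, $n\geq3$, and let $P$ be a projective plane disjoint from $\Sigma$. Every transversely holomorphic conjugacy from $\F$ on a neighborhood of $P$ to $\F'$ on some open set is leafwise homotopic near $P$ to a projective transformation, which maps $\F$ to $\F'$.
\end{theorem}

The next statement is a counterpart of the main theorem of \cite{Ram14}.

\begin{corollary}\label{cor:infinity}
Let $n\geq4$. Let $\F,\F'$ be foliations of degree at least two on $\P^n$ that leave the hyperplane at infinity invariant, and suppose $\F$ has finitely many singular points on it. If a transversely holomorphic conjugacy between neighborhoods of this hyperplane maps the hyperplane to itself, then $\F$ and $\F'$ are affine equivalent.
\end{corollary}

We turn to topological rigidity. Fix the flag $\Pi_k=\{x_{k+1}=\dots=x_n=0\}\subset\P^n$, $1\leq k\leq n$, and write $\ell=\Pi_1$. Let $\A^n_d$ be the class of foliations of degree $d$ that leave every $\Pi_k$ invariant. Its members are polynomial vector fields on $\C^n=\P^n\setminus\Pi_{n-1}$, and $\A^2_d$ is the classical class of plane foliations with an invariant line.

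\begin{theorem}\label{thm:flag}
For all $d\geq n\geq2$, Lebesgue almost every foliation in $\A_d^n$ is ideally rigid.
\end{theorem}

If the conjugacy preserves the hyperplane at infinity, the projective map we obtain is affine. Invariant subvarieties are not essential: the rigidity near the identity found by Loray and Rebelo \cite{LR03} turns out to be ideal rigidity.

\begin{corollary}\label{cor:open}
For all $n\geq3$ and $d\geq2$, the space of all foliations by curves of degree $d$ on $\P^n$ contains a nonempty open set of ideally rigid foliations.
\end{corollary}

In the plane, a differentiable form of rigidity holds even where structural stability occurs.

\begin{corollary}\label{cor:C1}
Let $\F$ be any foliation of degree at least two on $\P^2$ with hyperbolic singularities. If $\F'$ is topologically equivalent to $\F$ by a conjugacy that is a $C^1$ diffeomorphism on the regular set, then $\F'$ is projectively equivalent to $\F$.
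\end{corollary}

\begin{remark}
Theorem \ref{thm:main} fails without ampleness, as one sees by varying the fiber of a product of two curves. It also fails for arbitrary singularities of codimension two (compare \cite{Tey09}). Take $p=x^4$, $q=x^4+x^2$, and a homeomorphism $\psi$ of $\C$ that agrees near $\infty$ with a branch of $q^{-1}\circ p$. The map $(x,y)\mapsto(\psi(x),\,y-p(x)+q(\psi(x)))$ extends to a transversely holomorphic conjugacy on $\P^2$ between the cubic foliations with first integrals $y-p(x)$ and $y-q(x)$. A projective equivalence would preserve the line at infinity and the unique singular point. It would then relate $p''$ and $q''$ by an affine substitution and a constant factor, but only $p''$ has a double root.
\end{remark}

\subsection{Genericity assumptions}\label{subsec:generic}

Genericity is needed only in Theorem \ref{thm:flag}. The holonomy group $G$ of $\ell\setminus\Sigma$ is a subgroup of $\Diff(\C^m,0)$, $m=n-1$, and the flag makes its linear parts upper triangular. We prove ideal rigidity for every $\F\in\A^n_d$, $d\geq2$, with the following properties.
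\begin{enumerate}[(i)]
\item All singular points are hyperbolic.
\item The line $\ell$ is the only irreducible invariant algebraic curve.
\item The diagonals of the linear parts of $G$ are dense in $(\C^*)^m$.
\item For each $j<m$, the $2\times2$ blocks of the linear parts in rows and columns $j,j+1$ form a non--commutative group.
\item The holonomy group of $\ell\setminus\Sigma$ inside $\Pi_2$ is non--commutative.
\end{enumerate}
Section \ref{sec:generic} shows that these hold almost everywhere when $d\geq n$. Only (iii) uses this inequality. We do not decide whether a generic polynomial vector field on $\C^n$, $n\geq3$, with no invariant flag is ideally rigid.

\section{Structure of the work}

\subsection{Ideas behind the proof of Theorem \ref{thm:main}}

Since $K_{\F'}$ is ample, the leaves of $\F'$ carry complete metrics of negative curvature (cf.~\cite{CGM95}). Attach to each $x\in X^*$ the universal cover of the leaf through $H(x)$. Because $H$ is transversely holomorphic, these surfaces form a complex manifold $Y$ over $X^*$. A holomorphic section of $Y$ is a holomorphic map leafwise homotopic to $H$. The linearization of this problem is governed by $H^1(X,T_\F)$, which vanishes by Kodaira's theorem; this is the mechanism behind the rigidity of unfoldings in \cite{GM89}.

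We solve the nonlinear problem on a compact surface by finding a harmonic section and proving that it is holomorphic. The fibers are not compact and the family is not locally trivial, so the difficulty is to keep the section from escaping to infinity. We show that an escaping sequence would yield a unit section of class $W^{1,2}$ of a line bundle with nonzero Chern class, which cannot exist. In higher dimensions we glue the solutions found on the surfaces that miss $\Sigma$. This is why the nature of the singularities does not matter.

Several tools are borrowed. The Bochner formula of Section \ref{sec:key} is a relative version of Siu's \cite{Siu80}, which Diederich and Ohsawa \cite{DO85} applied to flat disc bundles. The formula for the distance between sections follows Schoen and Yau \cite{SY79}. The continuity method is modelled on that of Uhlenbeck and Yau \cite{UY86}, with the starting device of \cite{LT95}. For families of compact curves, uniqueness of holomorphic sections in a homotopy class is a form of the rigidity theorem of Imayoshi and Shiga \cite{IS88}. The renormalization in Section \ref{sec:holonomy} comes from \cite{Ily78,LR03}.

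\subsection{Three fundamental lemmas}

\begin{definition}
A \emph{Hadamard family} over a complex manifold $M$ is a surjective holomorphic submersion $p\colon Y\to M$ whose fibers are connected and simply connected curves, together with a smooth Hermitian metric on $V=\ker dp$ such that:
\begin{enumerate}[(a)]
\item every fiber is complete;
\item the form $\Theta=i\partial\bar\partial\log|v|^2$, where $v$ is a local holomorphic frame of $V$, is semipositive on $Y$.
\end{enumerate}
Continuous sections $u$ exist and are all homotopic (Section \ref{sec:definitions}). We put $c(Y)=c_1(u^*V)\in H^2(M,\R)$.
\end{definition}

\begin{key}
Let $Y$ be a Hadamard family over a compact connected K\"ahler manifold $M$.
\begin{enumerate}[(a)]
\item If $c(Y)\neq0$, there is at most one holomorphic section.
\item If $M$ is a surface and $c(Y)^2\neq0$, there is a holomorphic section.
\item Suppose the family in (b) is the restriction of a Hadamard family over a K\"ahler manifold to a surface $M_t$ that varies smoothly with $t$. Then its holomorphic section $u_t(x)$ is of class $C^1$ in $(t,x)$.
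\end{enumerate}
\end{key}

Let $X\subset\P^N$ have dimension $n$, and let $\S$ be an open set of linear subspaces of codimension $n-2$ transverse to $X$. Let $U$ be the union of the surfaces $X\cap\Lambda$, $\Lambda\in\S$. We call $U$ \emph{swept by surfaces} if the set $\S_x=\{\Lambda\in\S:x\in\Lambda\}$ is connected for every $x\in U$. For $n=2$ this just means $U=X$.

\begin{main}
Let $K_{\F'}$ be ample.
\begin{enumerate}[(a)]
\item Let $U\subset X$ be swept by surfaces. Let $H\colon U\to X'$ be continuous, holomorphic near a finite set and transversely holomorphic outside that set. If $\pm H^*c_1(K_{\F'})$ is the restriction of an ample class on $X$, then $H$ is leafwise homotopic to a holomorphic map.
\item Let $\Phi_0,\Phi_1$ be leafwise homotopic holomorphic maps from a compact connected Riemann surface to $X'^*$. If $\Phi_0$ is not constant, then $\Phi_0=\Phi_1$.
\end{enumerate}
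\end{main}

\begin{hol}
Let $G\subset\Diff(\C^m,0)$ be a group with upper triangular linear parts that satisfies (iii) and (iv). Suppose $G$ preserves a smooth curve tangent to the first axis and is non--commutative on it. If $h$ is a germ of homeomorphism of $(\C^m,0)$ with $hGh^{-1}\subset\Diff(\C^m,0)$, then $h$ is holomorphic or antiholomorphic.
\end{hol}

\subsection{Two lemmas about singular points}

\begin{lemma}\label{lem:straighten}
Let $n=2$, let $H$ be a transversely holomorphic conjugacy, and let $H(q)$ be a hyperbolic singular point of $\F'$. Then $q$ is hyperbolic. Moreover, a leafwise homotopy on $X^*$ supported near $q$ deforms $H$ to a transversely holomorphic map that extends biholomorphically across $q$.
\end{lemma}

\begin{proof}
By Poincar\'e's theorem, $\F'$ is generated on a bidisc around $H(q)$ by $y_1\partial_1+\lambda y_2\partial_2$ with $\lambda\notin\R$. Write $H=(H_1,H_2)$ on a small ball $B$ around $q$. The set $\{H_j=0\}$ is an analytic curve in $B\setminus\{q\}$, hence in $B$ by the Remmert--Stein theorem. Let $g_j$ be a reduced equation of it.

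Near a point other than $q$ where $H_1=0$, the function $H_1H_2^{-1/\lambda}$ is a holomorphic submersion. So $H_1/g_1$ extends to a continuous function without zeros on $B\setminus\{q\}$. The same holds for $H_2/g_2$. As $B\setminus\{q\}$ is simply connected, $H_j=e^{a_j}g_j$ with $a_j$ continuous there.

Off the two curves, $a_2-\lambda a_1$ is locally the difference of the holomorphic functions $\log H_2-\lambda\log H_1$ and $\log g_2-\lambda\log g_1$. By the theorems of Riemann and Hartogs it is holomorphic on $B$. Absorbing its exponential into $g_2$, we obtain
\[ H=(e^{a}g_1,\,e^{\lambda a}g_2),\qquad a=a_1. \]
Shrink $B$ so that $g=(g_1,g_2)$ maps it into the bidisc. The maps $(e^{sa}g_1,e^{s\lambda a}g_2)$, $0\leq s\leq1$, form a leafwise homotopy from $g$ to $H$ in the punctured bidisc. Hence $g$ has local degree $\pm1$ at $q$, and so is biholomorphic there. It maps $\F$ to $\F'$, so $q$ is hyperbolic. Finally, replace $a$ by $\chi a$, where $\chi$ is a cutoff function equal to $0$ near $q$ and to $1$ near $\partial B$.
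\end{proof}

Let $\F\in\A^n_d$ and let $q\in\Pi_{k-1}$ be a hyperbolic singular point. Exactly one smooth invariant curve through $q$ in $\Pi_k$ is transverse to $\Pi_{k-1}$. We call it a \emph{transverse separatrix}.

\begin{lemma}\label{lem:closed}
Let $\F\in\A^n_d$ satisfy (i). Let $K$ be a nonempty closed union of leaves in $\P^n\setminus\Sigma$ that is disjoint from $\ell$. Then $K$ contains a leaf whose closure is an algebraic curve containing a transverse separatrix.
\end{lemma}

\begin{proof}
Let $k\geq2$ be the least index such that $K$ meets $\Pi_k$, and replace $K$ by $K\cap\Pi_k$. Let $q\in\Pi_{k-1}$ be singular. Choose coordinates $(x,y)$ on $\Pi_k$ in which $\Pi_{k-1}=\{x=0\}$ and the transverse separatrix is $\{y=0\}$. We may take as generator $v=x\partial_x+(A(x,y)y)\partial_y$, with $A(0,0)$ diagonal with non--real entries $\mu_j$.

The real flow of $iv$ preserves $|x|$. Along it, the form $\sum\operatorname{sign}(\Re i\mu_j)|y_j|^2$ has derivative at least $c|y|^2$ near $q$, with $c>0$. So an orbit with $y\neq0$ reaches a fixed small sphere $|y|=\delta$ in positive or negative time. If points of $K$ with $y\neq0$ accumulated at $q$, then $K$ would contain a point with $x=0$ and $|y|=\delta$, contrary to the choice of $k$. Thus near $\Pi_{k-1}$ the set $K$ is contained in finitely many transverse separatrices.

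On $\Pi_k\setminus\Pi_{k-1}=\C^k$ the foliation is given by a polynomial vector field. No leaf is bounded, since a bounded solution is entire and hence constant. So $K$ contains a punctured transverse separatrix. The set of points near which $K$ is not a single plaque is a bounded union of leaves, so it is empty. Therefore $K$ is an analytic curve in $\Pi_k\setminus\Sigma$. Its closure is algebraic by the theorems of Remmert--Stein and Chow.
\end{proof}

\section{From the lemmas to the theorems}

\subsection{Deducing Theorems \ref{thm:main} and \ref{thm:plane} from the Main Lemma}

Let $H$ be a conjugacy defined on a connected open set of regular points. Using exponential maps along the plaques, it induces a fiberwise open embedding of a neighborhood of the zero section of $T_\F$ into $H^*T_{\F'}$, which fixes the zero section. The Thom classes therefore correspond up to sign, and
\begin{equation}\label{eq:euler}
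H^*c_1(K_{\F'})=\pm c_1(K_\F).
\end{equation}
The sign is positive if $H$ preserves the orientation of the leaves and negative otherwise.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\Sigma$ has codimension at least three. Then so does the homeomorphic set $\Sigma'$. Embed $X$ in $\P^N$, and let $\S$ consist of all subspaces of codimension $n-2$ that are transverse to $X$ and miss $\Sigma$. For $x\in X^*$, Bertini's theorem and a dimension count show that $\S_x$ is a nonempty Zariski open subset of a Grassmannian. So $X^*$ is swept by surfaces. By \eqref{eq:euler} and the Main Lemma, $H|_{X^*}$ is leafwise homotopic to a holomorphic map $\Phi\colon X^*\to X'^*$.

Suppose instead that $n=2$ and $\F$ has hyperbolic singularities. Lemma \ref{lem:straighten}, applied to $H^{-1}$, shows that $\F'$ has hyperbolic singularities too. Applied to $H$, it makes this map holomorphic near $\Sigma$. The restriction $H^2(X,\R)\to H^2(X^*,\R)$ is injective, so \eqref{eq:euler} holds on $X$. The Main Lemma with $U=X$ again gives $\Phi$.

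In both cases the same argument gives a holomorphic map $\Psi\colon X'^*\to X^*$ leafwise homotopic to $H^{-1}$. Then $\Psi\circ\Phi$ is leafwise homotopic to the identity. Every point of $X^*$ lies on a compact curve contained in $X^*$, so part (b) of the Main Lemma gives $\Psi\circ\Phi=\mathrm{id}$. Likewise $\Phi\circ\Psi=\mathrm{id}$, and the same argument proves uniqueness.

Thus $\Phi$ is a biholomorphism of the regular sets that sends leaves to leaves, and it identifies $K_\F$ with $K_{\F'}$ there. By Hartogs' theorem it identifies $H^0(X,K_\F^k)$ with $H^0(X',K_{\F'}^k)$. For large $k$ these spaces embed $X$ and $X'$, so $\Phi$ extends to an isomorphism.
\end{proof}

\begin{remark}\label{rmk:orientation}
Since $\Phi^*K_{\F'}=K_\F$, equation \eqref{eq:euler} shows that a conjugacy as in Theorem \ref{thm:main} preserves the orientation of the leaves. So, for such foliations on $\P^n$, a topological equivalence cannot be transversely antiholomorphic. Otherwise its composition with complex conjugation would be transversely holomorphic and would reverse the leaves.
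\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Write $\C^{n+1}=\C^3\oplus\C^{n-2}$ with $P=\P(\C^3)$. Let $\S$ consist of the graphs of linear maps $\C^3\to\C^{n-2}$ of norm less than a small $\delta$. Each $\S_x$ is convex, so these planes sweep a neighborhood $U$ of $P$. The Main Lemma gives a holomorphic map $\Phi\colon U\to\P^n$ leafwise homotopic to $H$. Let $k\geq0$ be its degree on a line in $P$, and let $d,d'$ be the degrees of the foliations.

By \eqref{eq:euler}, $k(d'-1)=d-1$. On transversals $\Phi$ differs from $H$ by holonomy, so $d\Phi$ identifies the normal bundles of the two foliations. Their first Chern classes give $k(d'+n)=d+n$. Subtracting, we find $k=1$.

Meromorphic functions on a connected neighborhood of a plane in $\P^n$ are rational \cite{HM68}. So $\Phi$ is a rational map with no indeterminacy on $U$, and $k=1$ means that it is linear. The kernel of $d\Phi$ is contained in $T_\F$. If $\Phi$ were not invertible, it would be a projection from a point and $\F$ would have degree zero. Hence $\Phi$ is a projective transformation, and it maps $\F$ to $\F'$.
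\end{proof}

Corollary \ref{cor:infinity} follows by choosing $P$ inside the hyperplane at infinity. The map $\Phi$ sends an open part of this hyperplane into the hyperplane, so it is affine.

\subsection{Deducing Theorem \ref{thm:flag} from the Holonomy Lemma}

Let $\F$ satisfy (i)--(v), and let $H$ be a topological equivalence from $\F$ to $\F'$. It conjugates the holonomy group of $\ell\setminus\Sigma$ to the holonomy group of a leaf of $\F'$. By the Holonomy Lemma, after composing $H$ with complex conjugation if necessary, $H$ is transversely holomorphic near a point of $\ell\setminus\Sigma$.

The set of regular points near which $H$ is transversely holomorphic is an open union of leaves. Its complement is empty by Lemma \ref{lem:closed} and (ii). The foliation $\F$ has $1+d+\dots+d^n>n+1$ singular points. A foliation of degree at most one with finite singular set has at most $n+1$. So $\F'$ has degree at least two, and Theorem \ref{thm:main} and Remark \ref{rmk:orientation} show that $\F$ is ideally rigid. Together with Proposition \ref{prop:generic}, this proves Theorem \ref{thm:flag}.

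\subsection{Differentiable conjugacies in the plane}

\begin{proof}[Proof of Corollary \ref{cor:C1}]
Counting singular points as above, $\F'$ has degree at least two. By Theorem \ref{thm:main} and Remark \ref{rmk:orientation}, it is enough to show that a conjugacy of class $C^1$ preserving the transverse orientation is transversely holomorphic. Its transverse Beltrami coefficient $\mu$ is a continuous section over $X^*$ of $N\otimes\overline N{}^{*}$, where $N=\mathcal O(d+2)$ is the normal bundle. The function $|\mu|$ is constant along the leaves.

Near a hyperbolic point, every local leaf other than the two separatrices accumulates on both of them. So $|\mu|$ is constant near each singular point. If $|\mu|$ were not constant, two of its level sets would be disjoint nonempty compact invariant subsets of $X^*$. But a foliation of $\P^2$ has at most one minimal set without singular points \cite{CLS88}. So $|\mu|$ is constant. The constant is zero, because $N\otimes\overline N{}^*$ has nonzero Chern class on $X^*$.
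\end{proof}

\section{Definitions and variation formulas}\label{sec:definitions}

Let $p\colon Y\to M$ be a Hadamard family. The fibers are complete, simply connected and nonpositively curved. By the Cartan--Hadamard theorem, the fiberwise exponential map $V\to Y\times_MY$ is a diffeomorphism. So any two sections are joined by a unique \emph{geodesic homotopy}, which is smooth if they are. Local smooth sections can be patched along geodesics with a partition of unity, so a global smooth section $u_0$ exists. The exponential map identifies $Y$ with the line bundle $E=u_0^*V$.

From now until the end of Section \ref{sec:key}, $(M,\omega)$ is compact, connected and K\"ahler. The points of $Y$ within a given fiberwise distance of $u_0$ then form a compact set.

Take coordinates $(x,w)$ on $Y$ with $p(x,w)=x$, and write $|\partial_w|^2=e^\varphi$. The Chern connection of $V$ is $\nabla\partial_w=\partial\varphi\otimes\partial_w$, with curvature $i\Theta$. We denote its pull--backs by $\nabla$ as well. Let $L\geq0$ be the Levi form of $\varphi$. Hermitian forms are linear in the first argument.

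For a smooth section $w=u(x)$, the form $\eta=\bar\partial u\otimes\partial_w$ is a well--defined $(0,1)$--form with values in $u^*V$. Let $\tau(u)$ be the $\omega$--trace of $\nabla^{1,0}\eta$. We call $u$ \emph{harmonic} if $\tau(u)=0$. At a point where the coordinates $x$ are unitary for $\omega$, put
\[ \eta_i=u_{\bar i}\,\partial_w,\qquad \theta_i=\partial_i+u_i\,\partial_w,\qquad \Delta=\sum\partial_i\partial_{\bar i},\qquad |\nabla\sigma|^2=\sum\big(|\nabla_i\sigma|^2+|\nabla_{\bar i}\sigma|^2\big). \]
Then
\begin{equation}\label{eq:tau}
\tau(u)=\sum\nabla_i\eta_i=\sum\big(u_{i\bar i}+(\varphi_i+\varphi_wu_i)u_{\bar i}\big)\partial_w .
\end{equation}

\begin{proposition}\label{prop:variation}
Let $u_s$ be a smooth family of sections and let $\sigma=\partial_su_s$. Where $\sigma\neq0$ put
\[ e=\sigma/|\sigma|,\qquad \xi_i=\theta_i-\langle e,\eta_i\rangle e,\qquad Q=\sum L(\xi_i,\xi_i)\geq0. \]
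Then
\begin{align}
[\nabla_s,\nabla_i]&=|\sigma|\,L(\xi_i,e),\label{eq:comm}\\
\Delta|\sigma|^2&=2\Re\langle\nabla_s\tau(u_s),\sigma\rangle+|\nabla\sigma|^2+|\sigma|^2Q,\label{eq:bochner}
\end{align}
where the terms involving $L$ are read as zero if $\sigma=0$.
\end{proposition}

\begin{proof}
In coordinates, $\nabla_s=\partial_s+\varphi_w\,\partial_su$, $\nabla_i=\partial_i+\varphi_i+\varphi_wu_i$ and $\nabla_{\bar i}=\partial_{\bar i}+\varphi_wu_{\bar i}$. Direct differentiation gives
\[ \nabla_s\eta_i=\nabla_{\bar i}\sigma,\qquad [\nabla_s,\nabla_i]=L(\theta_i,\sigma)-L(\sigma,\eta_i),\qquad [\nabla_{\bar i},\nabla_i]=L(\theta_i,\theta_i)-L(\eta_i,\eta_i). \]
Write $\eta_i=b_ie$, so that $\xi_i=\theta_i-\bar b_ie$. The second identity is then \eqref{eq:comm}. The three identities together yield
\begin{align*}
\nabla_s\tau&=\sum\nabla_i\nabla_{\bar i}\sigma+\sum b_i\big(L(\theta_i,e)-\bar b_iL(e,e)\big)\sigma,\\
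\Delta|\sigma|^2&=2\Re\sum\langle\nabla_i\nabla_{\bar i}\sigma,\sigma\rangle+|\nabla\sigma|^2+|\sigma|^2\sum\big(L(\theta_i,\theta_i)-|b_i|^2L(e,e)\big).
\end{align*}
Substitute the first line into the second. The coefficient of $|\sigma|^2$ becomes
\[ \sum\Big(L(\theta_i,\theta_i)-2\Re\big(b_iL(\theta_i,e)\big)+|b_i|^2L(e,e)\Big)=Q.\qedhere \]
\end{proof}

Now let $u_s$, $0\leq s\leq1$, be a geodesic homotopy. Then $\nabla_s\sigma=0$, and $\rho=|\sigma|$ is the distance between $u_0$ and $u_1$. Integrating \eqref{eq:bochner} in $s$ gives
\begin{equation}\label{eq:rho2}
\Delta\rho^2=2\Re\langle\tau(u_1),\sigma_1\rangle-2\Re\langle\tau(u_0),\sigma_0\rangle+\int_0^1\big(|\nabla\sigma|^2+\rho^2Q\big)\,ds.
\end{equation}
Where $\rho>0$ we have $|\nabla\sigma|^2=|\nabla\rho|^2+\rho^2|\nabla e|^2$ and $\Delta\rho^2=2\rho\Delta\rho+|\nabla\rho|^2$. In terms of the arc length $t=\rho s$, this gives
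\begin{equation}\label{eq:rho}
\Delta\rho=\Re\langle\tau(u_1),e_1\rangle-\Re\langle\tau(u_0),e_0\rangle+\frac12\int_0^\rho\big(|\nabla e|^2+Q\big)\,dt.
\end{equation}

\section{Analysis of the harmonic section equation}

Assume $c(Y)\neq0$ and fix a smooth section $u_0$. For a section $u$, let $\nu(u)=\sigma_1$ be the final velocity of the geodesic homotopy from $u_0$ to $u$. It is the fiberwise gradient of $\rho^2/2$. We study the equation
\begin{equation}\label{eq:eps}
\tau(u)=\varepsilon\,\nu(u),\qquad 0\leq\varepsilon\leq1.
\end{equation}

\subsection{The distance estimate}

\begin{proposition}\label{prop:C0}
The distance from $u_0$ to a smooth solution of \eqref{eq:eps} is bounded independently of the solution and of $\varepsilon$.
\end{proposition}

\begin{proof}
All constants below depend only on $Y$, $\omega$ and $u_0$. Let $A=\max|\tau(u_0)|$. Let $B$ bound $L(e,e)$ over unit vertical vectors at points within distance $1$ of $u_0$.

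\emph{Step 1: a differential inequality.} At a point where $\rho>0$ write $\nabla_ie=a_ie$, so that $|\nabla e|^2=2|a|^2$. Since $\nabla_se=0$, equation \eqref{eq:comm} gives $\partial_ta_i=L(\xi_i,e)$. Put $l=\min(\rho,1)$. The Cauchy--Schwarz inequality for $L$ gives $|\partial_ta|^2\leq BQ$ for $t\leq l$. Therefore
\[ |a(0)|^2\leq2|a(t)|^2+2B\int_0^lQ\,dt,\qquad 0\leq t\leq l. \]
Integrate this over $[0,l]$ and insert the result in \eqref{eq:rho}. Since $\Re\langle\tau(u),e_1\rangle=\varepsilon\rho\geq0$, we find $\kappa>0$ such that
\[ \Delta\rho\geq-A+\kappa\, l\,|\nabla e_0|^2 . \]
Introduce the smooth function $r=\sqrt{1+\rho^2}$ and the smooth section $\psi=\sigma_0/r$ of the fixed bundle $E$. Where $\rho>0$,
\[ \Delta r=\frac\rho r\,\Delta\rho+\frac{|\nabla\rho|^2}{2r^3},\qquad |\nabla\psi|^2=\frac{|\nabla\rho|^2}{r^6}+\frac{\rho^2}{r^2}|\nabla e_0|^2,\qquad \frac\rho r\leq l. \]
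Taking $\kappa\leq1/2$, we conclude that
\begin{equation}\label{eq:central}
\Delta r\geq-A+\kappa|\nabla\psi|^2 .
\end{equation}
This extends by continuity to the closure of $\{\rho>0\}$, and it is trivial on the interior of $\{\rho=0\}$. So it holds on all of $M$.

\emph{Step 2: escape produces a unit section.} Integrating \eqref{eq:central} bounds $\psi$ in $W^{1,2}$, because $|\psi|\leq1$. Moreover $\Delta r\geq-A$, and the Green function of $M$ is bounded below, so $\int_M(\max r-r)\leq C$. Suppose $\max r\to\infty$ along a sequence of solutions. Then $r\to\infty$ in measure, so $|\psi|^2=1-r^{-2}\to1$ in measure. By Rellich's theorem a subsequence converges in $L^2$ to a section $\psi_\infty\in W^{1,2}(M,E)$ with $|\psi_\infty|=1$ almost everywhere.

\emph{Step 3: there is no such section.} Let $R$ be the curvature of $E$. The identity
\[ d\langle\nabla\psi,\psi\rangle=|\psi|^2R-\langle\nabla\psi\wedge\nabla\psi\rangle \]
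holds for smooth sections. By approximation it holds for $W^{1,2}$ sections in the sense of currents. For a unit section we have $\nabla\psi_\infty=i\beta\psi_\infty$, with $\beta$ a real $1$--form in $L^2$. The last term is then $\beta\wedge\beta=0$, and so $R=i\,d\beta$. This contradicts $c(Y)\neq0$.
\end{proof}

\subsection{Higher derivatives and the linearization}

\begin{proposition}\label{prop:Ck}
The solutions of \eqref{eq:eps} are bounded in every $C^k$ norm, uniformly in $\varepsilon$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:C0} they take values in a compact subset of $Y$. In view of \eqref{eq:tau} and the $L^p$ and Schauder estimates, it is enough to bound $|du|$.

Suppose that $K_j=\max|du_j|\to\infty$, the maximum being attained at $x_j\to x$. In a chart that is unitary at $x$, put $v_j(\zeta)=u_j(x_j+\zeta/K_j)$. These maps have uniformly bounded derivatives. By the same elliptic estimates, a subsequence converges in $C^2_{\mathrm{loc}}$ to a bounded nonconstant map $v$ from $\C^{\dim M}$ to the fiber $Y_x$. The limit satisfies $\sum(v_{i\bar i}+\varphi_wv_iv_{\bar i})=0$, so it is a harmonic map.

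This contradicts the Liouville theorem for nonpositively curved targets \cite{Che80}. Indeed, $\Delta\operatorname{dist}(v,v(0))^2\geq c|dv|^2$ with $c>0$, so the mean of $|dv|^2$ on the ball of radius $R$ is $O(R^{-2})$. As $|dv|^2$ is subharmonic, it vanishes.
\end{proof}

\begin{proposition}\label{prop:linear}
At every solution, the linearization of \eqref{eq:eps} is an isomorphism $C^{2,\alpha}\to C^{\alpha}$.
\end{proposition}

\begin{proof}
It sends $\sigma$ to $\nabla_s\tau-\varepsilon\nabla_s\nu$, computed for a variation with velocity $\sigma$. This operator is $\sum\nabla_i\nabla_{\bar i}$ plus terms of order zero, so it is Fredholm of index zero. The squared distance is convex on each fiber, so $\Re\langle\nabla_s\nu,\sigma\rangle\geq0$. For $\sigma$ in the kernel, \eqref{eq:bochner} therefore gives $\Delta|\sigma|^2\geq|\nabla\sigma|^2$. Integration shows that $\sigma$ is parallel. The bundle $u^*V$ is not trivial, so $\sigma=0$.
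\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

\subsection{Uniqueness and existence of harmonic sections}

Assume $c(Y)\neq0$. If $u_0$ and $u_1$ are harmonic, then $\rho^2$ is subharmonic by \eqref{eq:rho2}, hence constant. If it were positive, $\sigma_0$ would trivialize $u_0^*V$. So $u_0=u_1$. Holomorphic sections are harmonic, and part (a) follows.

For existence, take any smooth section $u_1$ and define the reference section by $u_0=\exp_{u_1}(-\tau(u_1))$. Then $\nu(u_1)=\tau(u_1)$, so $u_1$ solves \eqref{eq:eps} with $\varepsilon=1$. The set of $\varepsilon\in[0,1]$ for which a solution exists is open by Proposition \ref{prop:linear} and closed by Proposition \ref{prop:Ck}. Hence there is a harmonic section $u$.

\subsection{Harmonic sections are holomorphic}

Let $M$ be a surface with $c(Y)^2\neq0$. The expression $\nabla_{\bar i}\eta_j=(u_{\bar i\bar j}+\varphi_wu_{\bar i}u_{\bar j})\partial_w$ is symmetric in $i$ and $j$. So the covariant exterior derivative $\alpha=d^\nabla\eta$ has type $(1,1)$. It is primitive because $\tau(u)=0$. Computing in a local unitary frame, Stokes' theorem for the $3$--form $\alpha\wedge\bar\eta$ gives
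\begin{equation}\label{eq:siu}
0=\int_M\alpha\wedge\bar\alpha-\int_Mu^*\Theta\wedge i\bar\eta\wedge\eta .
\end{equation}
Since $\alpha$ is primitive, $\alpha\wedge\bar\alpha$ is a negative multiple of $|\alpha|^2\omega^2$.

At a point where $\eta\neq0$, choose unitary coordinates with $\eta_2=0$. Then $u_*\partial_2=\theta_2$, and $u^*\Theta\wedge i\bar\eta\wedge\eta$ is a positive multiple of $|\eta|^2L(\theta_2,\theta_2)\,\omega^2$. So both terms in \eqref{eq:siu} vanish identically. Thus $\alpha=0$, and $L(\theta_2,\theta_2)=0$ wherever $\eta\neq0$. At such a point $\theta_2$ lies in the kernel of the semipositive form $\Theta$, and consequently $(u^*\Theta)^2=0$.

On the other hand $\int_M(u^*\Theta)^2=4\pi^2c(Y)^2\neq0$. Hence $\eta$ vanishes on a nonempty open set. The equation $\alpha=0$ reads
\[ \partial_iu_{\bar j}+(\varphi_i+\varphi_wu_i)u_{\bar j}=0\qquad\text{for all }i,j. \]
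So on each complex line in a chart, $u_{\bar j}$ is locally an antiholomorphic function times a function without zeros. It follows that the interior of $\{\eta=0\}$ is closed. Therefore $\eta=0$, which proves (b).

For (c), identify the surfaces $M_t$, and the families over them, smoothly with a fixed surface and a fixed line bundle. The equations $\tau=0$ then depend smoothly on $t$. By Proposition \ref{prop:linear} and the implicit function theorem, their solutions depend smoothly on $t$ in $C^{2,\alpha}$. By uniqueness, these solutions are the holomorphic sections. \qed

\section{Proof of the Main Lemma}

\subsection{The family of universal covers}

Give $T_{\F'}$ the metric dual to a positively curved metric on $K_{\F'}$. Consider curves $\xi(s)$ in $T_{\F'}$ that are parallel for the Chern connection and whose base curve $\gamma$ satisfies $\gamma'=\iota(\xi)$. They form a smooth flow on $T_{\F'}$. The flow preserves $|\xi|$, so it is complete. Over $\Sigma'$ it is stationary, and over a leaf it is the geodesic flow of a negatively curved metric. Put $\exp\xi=\gamma(1)$. On the fiber over a regular point, $\exp$ is the universal covering of the leaf.

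Let $M$ be a complex manifold and let $H\colon M\to X'$ be continuous, holomorphic near a finite set and transversely holomorphic elsewhere. Define the topological space
\[ Y=H^*T_{\F'},\qquad p(x,\xi)=x,\qquad \pi(x,\xi)=\exp\xi . \]

\begin{proposition}\label{prop:family}
The space $Y$ has a complex structure for which $p$ is a submersion, $\pi$ is holomorphic and $V\cong\pi^*T_{\F'}$. With the induced metric it is a Hadamard family, and $c(Y)=-H^*c_1(K_{\F'})$.
\end{proposition}

\begin{proof}
Let $(x_0,\xi_0)\in Y$ with $H(x_0)$ regular. Take flow box coordinates $(z,w)$ around $\exp\xi_0$, with $z$ constant on plaques. Then $(p,w\circ\pi)$ is a homeomorphism from a neighborhood of $(x_0,\xi_0)$ onto an open subset of $M\times\C$. We use it as a chart. Near this point $z\circ\pi=g\circ z_0\circ H\circ p$, where $z_0$ defines $\F'$ near $H(x_0)$ and $g$ is the holonomy along the geodesic of $\xi_0$. This is a holomorphic function of $x$. So $\pi$ is holomorphic in these charts, and the changes of charts are holomorphic.

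Now let $H(x_0)$ be singular, so that $H$ is holomorphic near $x_0$. Fix a generator $v$ of $\F'$ near $H(x_0)$, with complex flow $\phi_t$. For $\xi$ near the fiber over $H(x_0)$, write $\xi(s)=a(s)v$ and put $t(\xi)=\int_0^1a\,ds$. The function $t$ is smooth and restricts to a linear isomorphism on that fiber. So $(p,t)$ gives charts along the fiber. In them $\pi=\phi_t(H(x))$ is holomorphic, and hence they are compatible with the previous charts. The assignment $\partial_t\mapsto v$ extends the isomorphism $d\pi\colon V\to\pi^*T_{\F'}$ across this fiber.

Each fiber of $p$ is the universal cover of a leaf or a Euclidean plane. The form $\Theta$ is the pull--back by $\pi$ of a K\"ahler form. The zero section satisfies $\pi\circ u=H$, which gives $c(Y)$.
\end{proof}

For any continuous section $u$, the map $\pi\circ u$ is leafwise homotopic to $H$. Conversely, suppose $H$ takes values in $X'^*$. Lifting paths to the universal covers of the leaves turns a leafwise homotopy from $H$ to $\Phi$ into a continuous section $u$ with $\pi\circ u=\Phi$. The charts above show that $u$ is holomorphic if $\Phi$ is.

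Part (b) of the Main Lemma now follows by taking $H=\Phi_0$. The class $c(Y)$ is nonzero because $K_{\F'}$ is ample and $\Phi_0$ is not constant. So $\Phi_0$ and $\Phi_1$ come from the same section, by part (a) of the Key Lemma.

\subsection{Gluing the sections over surfaces}

Let $Y\to U$ be the family attached to the map $H$ of part (a). Since $\pm c(Y)$ is ample, it has nonzero square on every surface $S_\Lambda=X\cap\Lambda$, $\Lambda\in\S$, and nonzero degree on every compact curve in $U$. These surfaces are connected by the Lefschetz theorem. The Key Lemma gives a holomorphic section $u_\Lambda$ over each $S_\Lambda$. If $n=2$ we are done.

Let $n\geq3$. By part (c) of the Key Lemma, $(\Lambda,x)\mapsto u_\Lambda(x)$ is a $C^1$ map on the incidence manifold $\{(\Lambda,x):x\in S_\Lambda\}$. This manifold submerses onto $U$ with fibers $\S_x$.

Fix $x\in U$ and consider a line in the Grassmannian of subspaces through $x$. Its members share a subspace $\Lambda_0\ni x$ of codimension $n-1$, and $X\cap\Lambda_0$ contains an irreducible compact curve through $x$. Apply part (a) of the Key Lemma on the normalization of this curve. It shows that $u_\Lambda(x)$ is the same for all $\Lambda\in\S_x$ on the line.

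The directions of such lines span the tangent spaces of $\S_x$, and $\S_x$ is connected. So $u(x)=u_\Lambda(x)$ does not depend on $\Lambda$, and $u$ is a $C^1$ section over $U$. The form $\bar\partial u$ vanishes on the planes $T_xS_\Lambda$, which span $T_xX$. Hence $u$ is holomorphic, and $\pi\circ u$ is the required map. \qed

\section{Proof of the Holonomy Lemma}\label{sec:holonomy}

\subsection{Flows in the closure of a pseudogroup}

Let $h$ be a homeomorphism between open subsets $U$ and $h(U)$ of $\C^m$. Call a biholomorphism $g$ between open subsets of $U$ \emph{compatible} if $hgh^{-1}$ is holomorphic. This property is preserved by composition, inversion and locally uniform limits. Let $J$ denote the standard complex structure.

\begin{lemma}\label{lem:flows}
Suppose that $2m$ holomorphic vector fields are independent over $\R$ on an open set $U_0\subset U$, and that their real local flows are compatible. Then $h$ is a smooth diffeomorphism on $U_0$. Every compatible map between open subsets of $U_0$ preserves $J'=h^*J$.
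\end{lemma}

\begin{proof}
Conjugating one of the flows by $h$ gives a continuous local flow $\psi_s$ of holomorphic maps. For small $\delta$, the map $\Psi=\delta^{-1}\int_0^\delta\psi_s\,ds$ is locally invertible, and $\Psi\circ\psi_s=\delta^{-1}\int_s^{s+\delta}\psi_{s'}\,ds'$ is $C^1$ in $s$. So $\psi_s$ is the flow of a holomorphic vector field.

The times of the $2m$ flows are smooth local coordinates on $U_0$, and in them $h$ is smooth. The rank of $dh$ is invariant under the flows, hence locally constant. It is maximal because $h$ is injective. The last assertion is the definition of compatibility.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
We use the following result of Loray and Rebelo \cite{LR03}. There is a nonempty open set of foliations of degree $d$ on $\P^n$ with finite singular set and dense leaves whose holonomy has \emph{large affine part}. This means that on some transverse ball, in suitable holomorphic coordinates, the local flows of the vector fields of $\mathfrak{sl}(m,\C)\ltimes\C^m$, $m=n-1$, are locally uniform limits of holonomy maps.

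Let $H$ be a topological equivalence from such a foliation to $\F'$, and let $h$ be the map it induces on the ball. Holonomy maps are compatible. By Lemma \ref{lem:flows}, $J'$ is constant and commutes with $\mathfrak{sl}(m,\C)$. For $m\geq2$ these matrices generate $M_m(\C)$ as a real algebra, so $J'=\pm J$. As the leaves are dense, $H$ is transversely holomorphic or antiholomorphic everywhere.

The degree of $\F'$ is at least two, since foliations of smaller degree have an invariant hyperplane. Theorem \ref{thm:main} and Remark \ref{rmk:orientation} finish the proof.
\end{proof}

\subsection{Triangular groups}

By (iii), some $f\in G$ has diagonal entries $\mu_j$ with
\[ 1>|\mu_1|>\dots>|\mu_m|>|\mu_1|^2. \]
There are no resonances. By Poincar\'e's theorem we may assume that $f$ is linear and diagonal, with the linear parts of $G$ still triangular. The invariant curve is then the first axis. Let $U$ be a small polydisc on which $h$ is defined and $f$ is compatible.

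For $g\in G$, the maps $f^{-k}gf^k$ converge locally uniformly to the diagonal part of $Dg(0)$. Indeed, the entry $(i,j)$, $i<j$, is multiplied by $(\mu_j/\mu_i)^k$, and the nonlinear terms are $O(|\mu_1^2/\mu_m|^k)$. By (iii), every element $t$ of the diagonal torus $T$ is compatible on $U\cap t^{-1}U$. Lemma \ref{lem:flows} shows that $J'$ is a smooth $T$--invariant complex structure on the connected set $U_0=U\cap\{z_1\cdots z_m\neq0\}$. It suffices to prove that $J'=\pm J$ on $U_0$, because $h$ is continuous and Riemann's extension theorem then applies.

Suppose $m=1$. Then $J'$ is constant in the coordinate $\log z$, and it commutes with multiplication by $zg'(z)/g(z)$ for every $g\in G$. If $J'\neq\pm J$, this function is real, hence constant, and $g$ is linear. This contradicts the non--commutativity of $G$.

Suppose $m\geq2$. Let $\mathcal B$ be the group of invertible upper triangular matrices that are compatible near $0$. Conjugating by scalars shows that each $A\in\mathcal B$ is compatible on all of $U\cap A^{-1}U$. So $\mathcal B$ is closed. It contains $T$, and it contains the linear parts $Dg(0)=\lim_{s\to0}s^{-1}g(s\,\cdot)$.

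The Lie algebra of $\mathcal B$ is $T$--invariant, so it is the sum of the diagonal algebra and some root spaces. By (iv), for each $j<m$ some $A\in\mathcal B$ has $A_{j,j+1}\neq0$. Conjugating the diagonal algebra by $A$ shows that the root space $(j,j+1)$ occurs. Hence $\mathcal B$ is the whole triangular group.

Let $z\in U_0$ and $W=\{z_m=0\}$. The stabilizer of $z$ in $\mathcal B$ acts trivially on $\C z$, and on $W$ it acts as the full triangular group. Since $J'(z)$ commutes with it, $J'(z)$ preserves $W$ and $\C z$ and equals $\pm J$ on $W$. Replacing $h$ by $\bar h$ if necessary, we may assume the sign is positive.

The difference of two complex structures on a real plane is zero or invertible. So, by $T$--invariance, either $J'=J$ on $U_0$, or else at every $z\in U_0$
\[ \ker(J'-J)=W,\qquad \operatorname{im}(J'-J)=\C z. \]
In the second case every $g\in G$ preserves both of these distributions. So $g_m$ depends only on $z_m$, and $g$ maps lines through $0$ to lines through $0$. Hence $g(z)=c(z_m)\,Dg(0)z$ with $c$ holomorphic and $c(0)=1$. Then $G$ acts linearly on $W$, and thus commutatively on the first axis. This contradicts the hypothesis, so $J'=J$. \qed

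\section{Verification of the genericity assumptions}\label{sec:generic}

\begin{proposition}\label{prop:generic}
If $d\geq n\geq2$, almost every foliation in $\A_d^n$ satisfies (i)--(v).
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the vector space of sections of $T\P^n(d-1)$ tangent to the flag. They are represented by homogeneous vector fields $\sum v_i\partial_i$ of degree $d$ with $v_i$ in the ideal $(x_i,\dots,x_n)$ for $i\geq2$.

\emph{Conditions (i) and (ii).} Put $\Pi_0=\emptyset$. For $1\leq j\leq n$, let $I_j$ be the set of pairs $(v,q)$ with $v\in\mathcal P$, $q\in\Pi_j\setminus\Pi_{j-1}$ and $v(q)=0$. The value $v(q)$ can be any vector of $T_q\Pi_j$. So $I_j$ is a vector bundle over $\Pi_j\setminus\Pi_{j-1}$; it is irreducible and has the same dimension as $\mathcal P$. Null subsets of $I_j$ therefore project to null subsets of $\mathcal P$.

For $k>j$ consider, in the chart $x_0=1$, the system
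\[ \dot x_1=x_1(1-x_1+x_k),\qquad \dot x_i=a_ix_i(1-x_i)\quad(2\leq i\leq j),\qquad \dot x_i=a_ix_i\quad(i>j). \]
If $j=n$, omit the term $x_k$. Together with the point $q$ given by $x_1=\dots=x_j=1$ and $x_i=0$ for $i>j$, this system defines an element of $I_j$. For general $a_i$ the point $q$ is hyperbolic. So the non--hyperbolic pairs form a proper real analytic subset of $I_j$, which proves (i).

In the example, the transverse separatrix in $\Pi_k$ is parametrized by $x=x_k$. Along it, $u=1/x_1$ satisfies
\[ a_kx\,u'=1-(1+x)u,\qquad u(0)=1. \]
The Taylor coefficients obey $u_l=-u_{l-1}/(1+a_kl)$. So $u$ is entire and not a polynomial, hence transcendental.

For a general pair in $I_j$, expand $y=x_1/x_0$ as a power series in $x=x_k/x_0$ along the transverse separatrix. The coefficients are rational functions on $I_j$, regular at hyperbolic pairs with $x_0(q)\neq0$. For each $\delta$, linear dependence of the series $x^ay^b$, $a+b\leq\delta$, is an algebraic condition, and it fails in the example. So for almost every $v$ no transverse separatrix lies on an algebraic curve. If $C\neq\ell$ were an irreducible invariant curve, Lemma \ref{lem:closed} with $K=C\setminus\Sigma$ would give a contradiction. This proves (ii).

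\emph{Conditions (iii) and (iv).} Put $w=x_1/x_0$ and $z=(x_2,\dots,x_n)/x_0$. To first order along $\ell$, the foliation is given by
\[ \frac{dz}{dw}=\frac{a(w)-v_0(w)I}{v_1(w)-wv_0(w)}\,z=\sum_{i=1}^{d+1}\frac{A_i}{w-w_i}\,z,\qquad \sum A_i=I, \]
for generic $v_0,v_1$. Here $a(w)$ is an arbitrary upper triangular matrix of polynomials of degree at most $d-1$. So $A_1,\dots,A_d$ are arbitrary upper triangular matrices.

The monodromy around $w_i$ has diagonal $\exp(2\pi\sqrt{-1}\operatorname{diag}A_i)$. Almost every $m$--tuple in $(\C^*)^m$ generates a cocompact lattice, and almost every further element generates a dense subgroup of the quotient torus. Since $d\geq m+1$, this proves (iii).

For (iv), take $A_i=\varepsilon B_i$ for $i\leq d$. The monodromies are $M_i=I+2\pi\sqrt{-1}\,\varepsilon B_i+O(\varepsilon^2)$, so
\[ M_1M_2-M_2M_1=-4\pi^2\varepsilon^2[B_1,B_2]+O(\varepsilon^3). \]
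Thus the vanishing of a given $2\times2$ block of this commutator is a proper analytic condition.

\emph{Condition (v).} Restriction to $\Pi_2$ is a surjective linear map onto the corresponding space for $\A^2_d$. Commutativity of the holonomy group at infinity is an analytic condition there. It is proper because the generic group is non--solvable \cite{Shc84}.
\end{proof}

\end{document}
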